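\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{asm}{Assumption}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathcal E}
\def\G{\mathcal G}
\def\M{\mathcal M}
\def\K{\mathcal K}
\def\N{\mathcal N}
\def\oB{\overline B}
\def\str{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\title{Microlocal Analysis of Anisotropic Elastic Wave Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the recovery of a smooth, fully anisotropic stiffness tensor in three dimensions from the dynamic Dirichlet-to-Neumann map, the density being known. Among backgrounds that take values in a generic class of tensors and have nontrapping quasi-pressure (qP) rays, we find an open and dense set near which all 21 coefficients are uniquely determined, with H\"older stability of any exponent below one. Caustics are allowed, and neither analyticity nor material symmetry is assumed. The proof uses only singly reflected qP waves.
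\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

Rocks, crystals and composite materials are elastically anisotropic: at each point, their response to strain is described by a stiffness tensor with 21 independent components. A basic question in seismology and nondestructive testing is whether these 21 functions are determined by waves generated and recorded at the boundary of the body. For the scalar wave equation, the corresponding question was answered by the boundary control method \cite{BK92}. That method rests on a sharp unique continuation theorem, which is not available for anisotropic elasticity. The known uniqueness results require either a material symmetry or coefficients that are piecewise constant or analytic; see Sec.~\ref{subsec model}. To our knowledge, for general smooth stiffness tensors even local uniqueness has been open.

We prove local uniqueness and H\"older stability near generic backgrounds (Thm.~\ref{thm main}). The backgrounds need not be close to constant, and their rays may have arbitrary caustics. There is no gauge: the tensor itself is recovered. The result is local and generic, and the density is taken to be known. We do not prove global uniqueness, and we do not treat backgrounds that are exactly isotropic or have a mirror symmetry at some point.

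Our starting point is the analysis of the dense array by Felea, Gaburro, Greenleaf and Nolan \cite{FGGN}. There, the densely sampled side of the data selects a ray and the total travel time selects a point on it, so that the linearized scattering operator satisfies the Traveltime Injectivity Condition and can be inverted microlocally. We use this mechanism with a fixed incident beam and a dense family of receivers. Varying the incident beam then provides redundant information about each covector. This redundancy is used twice, first to separate the 21 coefficients and then to remove the kernel of the linearized problem.

In Sec.~\ref{sec model} we describe the model, review earlier work and state the theorem. Constant tensors are treated in Sec.~\ref{sec constant}, where a monodromy argument shows that qP reflection coefficients alone determine a perturbation of the stiffness (Prop.~\ref{prop span}). In Sec.~\ref{sec variable} we deduce that, for variable backgrounds, the linearized problem is stable modulo a finite dimensional kernel. Then, in Sec.~\ref{sec generic}, we differentiate with respect to the background and show that this kernel is generically trivial (Thm.~\ref{thm generic}). The nonlinear problem is handled in Sec.~\ref{sec nonlinear}. The genericity of our conditions on tensors and rays is verified in an appendix, Sec.~\ref{sec appendix}.

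\section{Scattering model, ray geometry and microlocal analysis}\label{sec model}

\subsection{Scattering model and linearization}\label{subsec model}

Let $\E$ be the 21-dimensional space of symmetric bilinear forms on real symmetric $3\times3$ matrices. A \emph{stiffness tensor} is a positive definite element of $\E$. With the density equal to one, a displacement $u$ in a medium $c(x)$ satisfies
\begin{equation}\label{eqn wave}
u_{tt}+L_cu=0,\qquad L_cu=-\operatorname{div}\big(c\,\str(u)\big),
\end{equation}
where $\str(u)$ is the symmetric part of $\nabla u$. Let $I=(-T/2,T/2)$, and let $\Omega$ be a smooth bounded domain. The Dirichlet-to-Neumann map $\N_c$ is defined by
$$
\langle \N_c\,u|_{\partial\Omega},v|_{\partial\Omega}\rangle=\int_I\int_\Omega \big[c(\str(u),\str(v))-u_t\cdot v_t\big]\,dx\,dt,
$$
where $u$ solves \eqref{eqn wave} and vanishes near $t=-T/2$, and $v$ vanishes near $t=T/2$. We write $\|\N_{c_1}-\N_{c_2}\|$ for the supremum of the difference of these forms over smooth boundary values with $C^2$ norms at most one. This is weaker than the usual operator norms.

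For isotropic media, the wave speeds are determined under simplicity or convexity hypotheses \cite{Ra00,SUV18}; rigidity of homogeneous Lam\'e systems was studied recently in \cite{ISY26}. Transversely isotropic media are treated in \cite{HUV20}, piecewise analytic media with symmetries in \cite{HNZ19}, and piecewise homogeneous media in \cite{CNO20}; see also \cite{Ca26} for finite dimensional stability. Obstructions to uniqueness for more general tensors are discussed in \cite{MR06}. De Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HILV} showed that a generic constant tensor is determined by a small piece of one sheet of its slowness surface. We borrow from them the idea of passing from one sheet to the others by irreducibility.

The closest work on reflection data is that of Burridge, de Hoop, Miller and Spencer \cite{BHMS98} and of Stolk and de Hoop \cite{SH02}. They extended the acoustic theory of \cite{Be85,NS97,KSV98} to anisotropic media and obtained microlocal inversion, modulo smooth errors, for the combinations of parameters that the data resolve. We show that all the parameters are resolved, and we remove the smooth errors.

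Fix a ball $B\supseteq\Omega$ centered at the origin. Our backgrounds are smooth on $\R^3$ and equal to a fixed tensor $c_\infty$ outside $B$. For sources $f,g\in C_0^\infty(I\times(\R^3\setminus\oB);\C^3)$, let $u^f$ be the forward solution of $u_{tt}+L_cu=f$ and $v^g$ the backward solution of $v_{tt}+L_cv=g$. For matrices $X,Y$, let $X\odot Y\in\E^*$ denote the functional $h\mapsto h(X,Y)$. The \emph{linearized scattering operator} acts on $\E$-valued distributions $h$ supported in $\oB$ by
$$
F_ch\,(f,g)=\Big\langle h,\int_I\str(u^f)\odot\str(v^g)\,dt\Big\rangle .
$$
For smooth $h$, an integration by parts gives
\begin{equation}\label{eqn first var}
F_ch\,(f,g)=-\frac{d}{d\epsilon}\Big|_{\epsilon=0}\iint u^f_{c+\epsilon h}\cdot g\,dx\,dt .
\end{equation}
Let $\|F_ch\|\in[0,\infty]$ be the supremum of $|F_ch(f,g)|$ over sources with $H^6$ norms at most one. The norm of $H^s(\R^3)$ is denoted by $\|\cdot\|_s$.

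\subsection{Ray geometry}\label{subsec rays}

For vectors, put $\xi\odot p=\frac12(\xi p^T+p\xi^T)$. The Christoffel matrix $\Gamma_c$, the form $\beta_c$ and the slowness polynomial $P_c$ are defined by
$$
p\cdot\Gamma_c(\xi)p=\beta_c(\xi,p)=c(\xi\odot p,\xi\odot p),\qquad P_c(\xi,\omega)=\det\big(\omega^2-\Gamma_c(\xi)\big),
$$
with $\Gamma_c$ symmetric. The matrices $\xi\odot p$ fill an open piece of the irreducible cubic $\{\det=0\}$, so $h\mapsto\beta_h$ is injective. By a dimension count, it maps $\E$ onto the biquadratic forms that are symmetric under $\xi\leftrightarrow p$.

\begin{defn}\label{def G}
$\G$ is the set of stiffness tensors $c$ such that

(i) the largest eigenvalue $\lambda(\xi)$ of $\Gamma_c(\xi)$ is simple for all real $\xi\ne0$;

(ii) the surface $\{P_c=0\}\subset\C\mathbb P^3$ has finitely many singular points;

(iii) $P_c$ is not invariant under any linear involution of $\R^3_\xi$ that fixes a plane and is not the identity; and

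(iv) for real matrices $M$ and $K=-K^T$, the form $\partial_\xi\beta_c\cdot M\xi+\partial_p\beta_c\cdot Kp$ is symmetric in $(\xi,p)$ only if $M-K$ is scalar.
\end{defn}

Condition (i) says that qP waves are strictly the fastest; it holds near every isotropic tensor. Among the tensors satisfying (i), $\G$ is open and dense (Prop.~\ref{prop G}). Note that $\G$ is invariant under rotations and positive scalings.

\begin{asm}\label{asm G}
$c(x)\in\G$ for every $x\in\R^3$.
\end{asm}

Let $p(x,\xi)$ be a smooth unit eigenvector for $\lambda(x,\xi)$, which exists since $\R^3\times S^2$ is simply connected, and let $\mu=\sqrt\lambda$. Since $\lambda$ is a maximum of positive definite quadratic forms in $\xi$, we have $\partial_\xi^2\lambda>0$. Thus $\Sigma_y=\{\xi:\mu(y,\xi)=1\}$ is smooth, centrally symmetric and positively curved. A \emph{ray} is the projection of an integral curve of the Hamilton field $H_\mu$ on $\{\mu=1\}$. Outside $B$, rays are straight lines.

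\begin{asm}[No trapping]\label{asm trap}
Every ray spends a time less than $T/2$ in $\oB$.
\end{asm}

Let $\M_T$ be the set of backgrounds satisfying both assumptions, with the $C^\infty$ topology. It is an open subset of an affine Fr\'echet space. Nothing is assumed about the propagation of shear waves.

A \emph{reflection pair} for $(y,\eta)$, $\eta\neq0$, consists of $\xi,\xi^*\in\Sigma_y$ with
\begin{equation}\label{eqn snell}
\omega(\xi-\xi^*)=\eta\quad\text{for some }\omega>0 .
\end{equation}
These pairs form a two-dimensional disc. The \emph{reflection coefficient} of a pair is
$$
b_{\xi,\xi^*}=(\xi\odot p)\odot(\xi^*\odot p^*)\in\E^*\setminus0,
$$
where $p,p^*$ are the corresponding eigenvectors. The pair is \emph{clean} if the rays $\gamma,\gamma^*$ starting at $y$ with covectors $\xi,\xi^*$ never satisfy $\gamma(t)=\gamma^*(t)\in\oB$ with $t\neq0$. For a clean pair, the two rays and the total travel time single out one scattering point. The initial velocities of $\gamma$ and $\gamma^*$ differ, so cleanness is an open condition on the pair and on $c$.

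We say that $c$ satisfies the \emph{Traveltime Injectivity Condition} (TIC) if every $(y,\eta)$ with $y\in\oB$ has at least one clean pair. By compactness, this is an open condition on $c$. It holds on a dense subset of $\M_T$ (Prop.~\ref{prop TIC}). Our main result is the following.

\begin{theorem}\label{thm main}
There is an open and dense set $\mathcal U\subset\M_T$, which contains the constant $c_\infty$ whenever $\M_T$ does, with the following property. Given $c_0\in\mathcal U$, a smooth domain $\Omega\subseteq B$ and $0<\nu<1$, there are a neighborhood $\mathcal V$ of $c_0$ and constants $m,\epsilon,C$ such that
$$
\|c_1-c_2\|_{C^1(\overline\Omega)}\le C\,\|\N_{c_1}-\N_{c_2}\|^{\nu}
$$
for all $c_1\in\mathcal V$ and all smooth stiffness fields $c_2$ on $\overline\Omega$ with $\|c_1-c_2\|_{C^m(\overline\Omega)}\le\epsilon$. In particular, $\N_{c_1}=\N_{c_2}$ implies $c_1=c_2$ in $\Omega$.
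\end{theorem}

The two media are not assumed to agree at $\partial\Omega$.

\subsection{Microlocal analysis}\label{subsec microlocal}

We use the standard calculus of classical pseudodifferential operators ($\Psi$DOs), geometric optics and Egorov's theorem. We also need the decoupling of a simple eigenvalue \cite{Ta75,SH02}. There are a $3\times1$ $\Psi$DO $\Pi$ of order 0 and a scalar $\Psi$DO $\Lambda$ of order 1, with principal symbols $p$ and $\mu$, such that
\begin{equation}\label{eqn decouple}
L_c\Pi-\Pi\Lambda^2\ \text{ is smoothing.}
\end{equation}
Indeed, at each order the component of the error orthogonal to $p$ is removed by correcting $\Pi$, since $\Gamma_c-\lambda$ is invertible on $p^\perp$, and the component along $p$ is removed by correcting $\Lambda$. The construction is local in $x$ and smooth in parameters.

\section{qP reflections: constant $c$}\label{sec constant}

In this section $c\in\G$ is constant and is omitted from the notation. By Def.~\ref{def G}(ii), $P$ is irreducible, and the hypersurface $\{P=0\}\subset\C^4$ is smooth in codimension one. By Serre's criterion, the ring $\C[\xi,\omega]/(P)$ is therefore integrally closed. At a smooth point of the surface, $\omega^2-\Gamma(\xi)$ has a one-dimensional kernel $\C p$, and its adjugate is a nonzero multiple of $pp^T$.

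\begin{prop}\label{prop span}
For each $\eta\ne0$, the coefficients $b_{\xi,\xi^*}$ of any nonempty open set of reflection pairs for $\eta$ span $\E^*$.
\end{prop}

\begin{proof}
After a rotation, $\eta$ is a positive multiple of $e_3$. Write $\xi=\zeta+se_3$ with $\zeta\perp e_3$. As a polynomial in $s$, $P$ has degree six and a constant leading coefficient. Its roots $s_1,\dots,s_6$ are thus integral over $\C[\zeta,\omega]$, and their Galois group $G$ is transitive. Let $D$ be the interior of the projection of $\Sigma$ to the $\zeta$-plane. For $\zeta\in D$ and $\omega=1$, the reflection pair is given by two simple roots $s_1>s_2$, which are analytic on $D$.

\smallskip
\emph{Step 1: $G$ is the full symmetric group.} A vertical line over $\partial D$ is tangent to $\Sigma$. At the point of tangency the two smaller eigenvalues of $\Gamma$ are less than 1, and they tend to $\infty$ in both directions along the line. Each of them therefore equals 1 somewhere on each side. Unless the line contains one of the finitely many singular points, these four roots are distinct. The point of tangency is a double root, so they are simple. Since $\Sigma$ is positively curved, $s_1$ and $s_2$ have a square root branching there. Hence $G$ contains the transposition $(1\,2)$.

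Say that $i\sim j$ if $i=j$ or $(i\,j)\in G$. This is a $G$-invariant equivalence relation, whose classes have a common size $r\in\{2,3,6\}$. If $r=6$, we are done. Otherwise, let $\sigma$ be the sum of the roots in the class of $s_1$. It is fixed by the stabilizer of $s_1$, so it lies in $\C(\zeta,\omega,s_1)$. It is integral, so it is a polynomial in $(\zeta,\omega,s_1)$, and by homogeneity we may take this polynomial to be linear. Applying $(1\,2)$ shows that the coefficient of $s_1$ vanishes. All classes thus have the same sum, $\sigma=\frac r6\sum s_j$. As $P$ is real and even in $\omega$, $\sigma$ is a real linear function of $\zeta$ alone.

If $r=2$, then $s\mapsto\sigma(\zeta)-s$ preserves $P$, contrary to Def.~\ref{def G}(iii). If $r=3$, then $\sigma-s_1-s_2$ is a root for all $\zeta\in D$ and $\omega=1$. At $\zeta=0$ this root is zero, which is impossible because $P(0,1)=1$.

\smallskip
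\emph{Step 2: the other modes.} Suppose that $h\in\E$ is annihilated by the given coefficients. Put $\xi_j=\zeta+s_je_3$, and let $p_j$ span the kernel of $\omega^2-\Gamma(\xi_j)$. The identity
\begin{equation}\label{eqn all modes}
h(\xi_i\odot p_i,\,\xi_j\odot p_j)=0
\end{equation}
holds for $(i,j)=(1,2)$ by analytic continuation. Replacing $p_j$ by the columns of $\adj(\omega^2-\Gamma(\xi_j))$ turns it into a polynomial identity in $(\zeta,\omega,s_1,s_2)$. By Step 1, \eqref{eqn all modes} holds for all $i\ne j$ and generic $(\zeta,\omega)$.

\smallskip
\emph{Step 3: $h=0$.} We use Stroh's first order formulation \cite{St62}. Define $R=R(\zeta)$ by $q\cdot Rp=c(e_3\odot q,\zeta\odot p)$, and put $Q=\Gamma(\zeta)$, $S=\Gamma(e_3)$. Then $\Gamma(\xi)=Q+s(R+R^T)+s^2S$. The vectors $w_j=(p_j,(R+s_jS)p_j)$ are eigenvectors, with eigenvalues $s_j$, of
$$
N=\begin{pmatrix}N_1&N_2\\ N_3+\omega^2&N_1^T\end{pmatrix},\qquad N_1=-S^{-1}R,\quad N_2=S^{-1},\quad N_3=R^TS^{-1}R-Q .
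$$
If $J$ exchanges the two blocks, then $JN$ is symmetric, so the $Jw_j$ are left eigenvectors. For $w=(p,\tau)$,
$$
w\cdot JNw=(\tau-Rp)\cdot S^{-1}(\tau-Rp)-p\cdot Qp+\omega^2p\cdot p .
$$
Let a dot denote the derivative with respect to $c$ in the direction $h$. Differentiating, we find $w\cdot J\dot Nw=-h(X,X)$, where $X=\zeta\odot p+e_3\odot S^{-1}(\tau-Rp)$. For $w=w_j$ we have $X=\xi_j\odot p_j$. By polarization, \eqref{eqn all modes} says that $\dot N$ is diagonal in the basis $w_j$. Therefore $[\dot N,N]=0$ for all $(\zeta,\omega)$.

The coefficient of $\omega^2$ in this commutator gives $\dot N_2=0$. Its upper left block then gives
\begin{equation}\label{eqn block}
[\dot N_1,N_1]=N_2\dot N_3 .
\end{equation}
For every stiffness tensor we have $Re_3=S\zeta$ and $Qe_3=R^T\zeta$, so that $N_1e_3=-\zeta$ and $N_3e_3=0$. Hence $\dot N_1e_3=\dot N_3e_3=0$. Applying \eqref{eqn block} to $e_3$ yields $\dot N_1(\zeta)\zeta=0$. But $N_1(\zeta)\zeta'$ is bilinear and symmetric in the horizontal vectors $\zeta,\zeta'$. Thus $\dot N_1=0$, and then $\dot N_3=0$ by \eqref{eqn block}. It follows that $\dot S=\dot R=\dot Q=0$, that is, $\Gamma_h=0$.
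\end{proof}

The next result will be used to rule out changes of coordinates.

\begin{prop}\label{prop conformal}
Let $h\in\E$ and let $M$ be a real matrix such that
$$
p(\xi)\cdot\Gamma_h(\xi)p(\xi)=\partial_\xi\lambda\cdot M\xi\quad\text{for all real }\xi\ne0 .
$$
Then $M+M^T$ is scalar. If $M=0$, then $h=0$.
\end{prop}

\begin{proof}
Let $H=\Gamma_h-\partial_\xi\Gamma\cdot M\xi$. The polynomial $\tr\big(H\adj(\omega^2-\Gamma)\big)$ vanishes on the real qP sheet, and hence on all of $\{P=0\}$. For generic complex $\xi$, $\Gamma$ has distinct eigenvalues and $H$ has zero diagonal in an orthonormal eigenbasis. Thus $H=[\Gamma,K]$ with $K=K(\xi)$ skew.

By Def.~\ref{def G}(ii), all eigenspaces of $\Gamma(\xi)$ are one-dimensional except at finitely many points of $\C\mathbb P^2$. Away from those points, a matrix commuting with $\Gamma$ is a polynomial in $\Gamma$, and so is symmetric. The map $K\mapsto[\Gamma,K]$ is therefore injective on skew matrices there, and $K$ extends holomorphically to the complement of a finite subset of $\C\mathbb P^2$. By Hartogs' theorem $K$ is constant, and it is real. We obtain
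$$
\beta_h=\partial_\xi\beta\cdot M\xi+\partial_p\beta\cdot Kp .
$$
By Def.~\ref{def G}(iv), $M-K$ is scalar. If $M=0$, then $K=0$ and $h=0$.
\end{proof}

\begin{corollary}\label{cor constant}
If $c_\infty\in\M_T$, then $c_\infty$ satisfies the TIC and $F_{c_\infty}$ is injective.
\end{corollary}

\begin{proof}
Rays are straight, so all pairs are clean. Let $\rho$ be the radius of $B$ times $\max_\Sigma|\xi|$. The ray along a diameter parallel to a maximizing $\xi$ crosses $B$ in time $2\rho$, so $T>4\rho$. Take $\rho_1$ slightly larger than $\rho$, and $\chi,\chi^*\in C_0^\infty(-\rho_1,\rho_1)$. After multiplication by a cutoff in $x$, equal to one near $\oB$, the plane waves $\chi(t-\xi\cdot x)p$ and $\chi^*(t-\xi^*\cdot x)p^*$ have the form $u^f$ and $v^g$.

If $F_{c_\infty}h=0$, the scalar distribution $b_{\xi,\xi^*}(h)$ thus annihilates $\psi''((\xi-\xi^*)\cdot x)$, where $\psi$ is the correlation of $\chi$ and $\chi^*$. Such $\psi$ span a dense subspace of $C_0^\infty(-2\rho_1,2\rho_1)$. The Radon transform of $b_{\xi,\xi^*}(h)$ in the direction $\xi-\xi^*$ therefore has zero second derivative. Having compact support, it vanishes. Hence $b_{\xi,\xi^*}(\hat h(\eta))=0$ for all pairs for $\eta$, and $\hat h=0$ by Prop.~\ref{prop span}.
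\end{proof}

\section{qP reflections: variable $c$}\label{sec variable}

We now localize the preceding argument, replacing plane waves by beams. For later use, we also record how the beams change with the background. Given a smooth $h$ supported in $\oB$, let $\dot u,\dot v,\dot\mu$ denote the derivatives of $u^f,v^g,\mu$ in the direction $h$, the sources being fixed. Define
\begin{equation}\label{eqn a}
a^-=\int_{-\infty}^0\dot\mu\circ\exp(sH_\mu)\,ds,\qquad a^+=\int_0^{\infty}\dot\mu\circ\exp(sH_\mu)\,ds .
\end{equation}
These functions are smooth on $T^*\R^3\setminus0$ by Assumption \ref{asm trap}. For a reflection pair at $y$, with $\omega$ as in \eqref{eqn snell}, put
\begin{equation}\label{eqn alpha}
\alpha(\xi,\xi^*)=\omega\big(a^-(y,\xi)+a^+(y,\xi^*)\big).
\end{equation}

\begin{lemma}\label{lem beams}
Let $c\in\M_T$, and let $(\xi_0,\xi_0^*)$ be a clean pair for $(y_0,\eta_0)$, $y_0\in\oB$. For $\theta$ in a conic neighborhood of $\eta_0$, $|\theta|\ge1$, there are sources $f_\theta,g_\theta$, with $H^6$ norms $O(|\theta|^7)$, whose waves satisfy
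\begin{align}
\int_I\str(u)\odot\str(v)\,dt&=e^{i\Phi(x,\theta)}b(x,\theta)+O(|\theta|^{-\infty}),\label{eqn prod}\\
\int_I\big[\str(\dot u)\odot\str(v)+\str(u)\odot\str(\dot v)\big]dt&=e^{i\Phi(x,\theta)}b'(x,\theta)+O(|\theta|^{-\infty})\label{eqn prod dot}
\end{align}
in $C^\infty$ near $\oB$. Here $\Phi$ is real and homogeneous of degree one, with $d_x\Phi(y_0,\theta)=\theta$. The classical symbols $b,b'$ have orders $2,3$ and are supported in an arbitrarily small neighborhood of $y_0$. At $(y_0,\eta_0)$, the principal part $b_2$ of $b$ is a nonzero multiple of $b_{\xi_0,\xi_0^*}$, and that of $b'$ is $-i\alpha(\xi_0,\xi_0^*)\,b_2$.
\end{lemma}

\begin{proof}
We keep the incident covector $\xi_0$ fixed. Since $\Sigma_{y_0}$ is strictly convex, the equation $\omega(\xi_0-\xi^*)=\theta$ determines smooth functions $\omega(\theta)>0$ and $\xi^*(\theta)\in\Sigma_{y_0}$, homogeneous of degrees one and zero. Near $y_0$, choose solutions $\phi(x)$ and $\phi^*(x,\theta)$ of $\mu(x,d\phi)=1$ which vanish at $y_0$ and have differentials $\xi_0$ and $\xi^*(\theta)$ there. Set $\Phi=\omega(\phi-\phi^*)$.

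Let $\chi_0\ge0$ be a cutoff to a small ball about $y_0$, with $\chi_0(y_0)=1$, and put
$$
w=e^{-it\Lambda}(\chi_0e^{i\omega\phi}),\qquad w^*=e^{-it\Lambda}(\chi_0e^{i\omega\phi^*}).
$$
We call a term negligible if it is $O(|\theta|^{-\infty})$ with all its derivatives. By \eqref{eqn decouple}, $\Pi w$ and $\Pi w^*$ solve \eqref{eqn wave} up to negligible errors. They are negligible outside thin tubes about the rays $\gamma,\gamma^*$ of the pair, provided that the ball and the cone of $\theta$ are small.

Near $t=\pm T/2$ these rays lie outside $\oB$. Let $\chi(t)$ rise from 0 to 1 on a short interval just after $-T/2$, ending before a time $t_0$ at which the tube about $\gamma$ has not yet reached $\oB$. Let $f_\theta$ be $[\partial_t^2,\chi]\Pi w$, cut off to a compact subset of $\R^3\setminus\oB$ containing that part of the tube. By the energy estimate, $u=\chi\Pi w$ up to a negligible error. In the same way we choose $g_\theta$ so that $v$ equals the complex conjugate of $\Pi w^*$, switched off just before $T/2$.

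Fix a small $t_1>0$. Since the pair is clean, the tubes do not meet near $\oB$ when $|t|\ge t_1/2$, so these times contribute negligibly. For $|t|\le t_1$, geometric optics gives
$$
u=e^{i\omega(\phi-t)}A(t,x,\theta),\qquad v=e^{-i\omega(\phi^*-t)}A^*(t,x,\theta).
$$
The principal parts of $A,A^*$ are $p(x,d\phi)$ and $p(x,d\phi^*)$, each multiplied by the transport of $\chi_0$ along the rays and by a factor $1+O(t)$. The oscillations in $t$ cancel in the product, which gives \eqref{eqn prod}. At $(y_0,\eta_0)$, the principal part is $\omega^2b_{\xi_0,\xi_0^*}$ times an integral with positive real part.

For \eqref{eqn prod dot}, apply \eqref{eqn decouple} to $c+\epsilon h$ and differentiate in $\epsilon$. The symbols of $\dot\Pi$ and $\dot\Lambda$ are supported over $\oB$. For $t\geq t_0$, the function
$$
\dot\Pi w-i\,\Pi\Big(\int_{t_0}^te^{-i(t-s)\Lambda}\dot\Lambda\,e^{i(t-s)\Lambda}\,ds\Big)w
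$$
solves $\dot u_{tt}+L_c\dot u=-L_hu$ up to a negligible error, and it is negligible near $t_0$. So it agrees with $\dot u$ up to a negligible error. By Egorov's theorem, the operator in parentheses is a $\Psi$DO of order one, with principal symbol $a^-$ near the ray. Thus $\dot u$ has the same form as $u$ for $|t|\le t_1$, with the principal amplitude multiplied by $-i\omega a^-(x,d\phi)$, and it is negligible outside the tube. For $v$ the time integral runs backward, and we take a complex conjugate. The corresponding factor is $-i\omega a^+(x,d\phi^*)$. Adding the two contributions proves the lemma.
\end{proof}

Let $\kappa(x,\theta)$ be a scalar symbol of order $-2$, elliptic at $(y_0,\eta_0)$ and supported in a small conic neighborhood of that point, in $|\theta|\geq1$. Define
\begin{equation}\label{eqn W}
Wk(x)=\int e^{-i\Phi(x,\theta)}\kappa(x,\theta)\,\big\langle k,\,e^{i\Phi(\cdot,\theta)}b(\cdot,\theta)\big\rangle\,d\theta ,
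\end{equation}
and define $W'$ in the same way with $b'$ in place of $b$. The matrix $\Phi_{x\theta}$ is close to the identity, so the usual change of the phase variable shows that $W$ and $W'$ are $\Psi$DOs of orders 0 and 1. Their principal symbols at $(y_0,-\eta_0)$ satisfy
\begin{equation}\label{eqn symbols}
\sigma(W)\in(\C\setminus0)\,b_{\xi_0,\xi_0^*},\qquad\sigma(W')=-i\alpha(\xi_0,\xi_0^*)\,\sigma(W).
\end{equation}

Fix $\ell=20$. Let $H_B^{-\ell}$ be the space of real $\E$-valued elements of $H^{-\ell}$ supported in $\oB$, and let $\K_c$ be the kernel of $F_c$.

\begin{theorem}\label{thm fredholm}
Suppose that $c_0\in\M_T$ satisfies the TIC. Then $\K_{c_0}$ is finite dimensional and consists of smooth fields. Let $\mathcal X\subset H^{-\ell}_B$ be its annihilator under the $L^2$ pairing. For all $c$ in a neighborhood of $c_0$,
\begin{equation}\label{eqn stable}
\|k\|_{-\ell}\le C\,\|F_ck\|,\qquad k\in\mathcal X .
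\end{equation}
\end{theorem}

\begin{proof}
Let $k\in H_B^{-\ell}$. By \eqref{eqn prod},
$$
|\langle k,e^{i\Phi}b\rangle|\le C|\theta|^{14}\|F_ck\|+C\|k\|_{-\ell-1}.
$$
Since $\|e^{-i\Phi}\kappa\|_{-\ell}=O(|\theta|^{-\ell-2})$, it follows that $\|Wk\|_{-\ell}\le C(\|F_ck\|+\|k\|_{-\ell-1})$. Also, if $k$ is any distribution supported in $\oB$ with $F_ck=0$, then the pairing decays rapidly and $Wk$ is smooth.

Clean pairs for $(y_0,\eta_0)$ form a nonempty open set. By Prop.~\ref{prop span} and \eqref{eqn symbols}, we can choose 21 of them such that the system
$$
\mathbf W=(W_1,\dots,W_{21})^T
$$
is elliptic at $(y_0,-\eta_0)$. Finitely many such systems cover the cosphere bundle over $\oB$. Microlocal parametrices then show that $\K_{c_0}\subset C^\infty$, and that
\begin{equation}\label{eqn semi}
\|k\|_{-\ell}\le C\big(\|F_ck\|+\|k\|_{-\ell-1}\big).
\end{equation}
The finitely many pairs used here remain clean when $c$ is perturbed slightly, and the constants involve only finitely many derivatives of $c$. Hence \eqref{eqn semi} holds uniformly near $c_0$. By Rellich's theorem, $\dim\K_{c_0}<\infty$.

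If \eqref{eqn stable} failed, there would be $c_j\to c_0$ and $k_j\in\mathcal X$ with $\|k_j\|_{-\ell}=1$ and $\|F_{c_j}k_j\|\to0$. A subsequence converges in $H^{-\ell-1}$ to some $k\in\mathcal X$. For fixed sources the waves converge in $C^\infty$, so $F_{c_0}k=0$. Thus $k=0$, which contradicts \eqref{eqn semi}.
\end{proof}

\section{Generic backgrounds}\label{sec generic}

A general principle, familiar from the study of generic eigenvalues \cite{Uh76}, is that a degeneracy which survives all perturbations must satisfy additional identities. We apply it to $\K_c$, perturbing the background by rough fields. If $h\in\K_c$ survives, then the travel time shifts that $h$ causes in the waves reflected by such a field must be reproduced by a change of the field itself. The data are too redundant to allow this.

\begin{theorem}\label{thm generic}
The set $\mathcal U$ of $c\in\M_T$ that satisfy the TIC and have $\K_c=0$ is open and dense in $\M_T$.
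\end{theorem}

\begin{proof}
Openness follows from \eqref{eqn stable}. That estimate also shows that $\K_c\cap\mathcal X=0$ for $c$ near $c_0$, so $\dim\K_c$ is upper semicontinuous on the open set where the TIC holds. It is therefore locally constant on an open and dense part of that set.

By Prop.~\ref{prop TIC} and Baire's theorem, it suffices to prove that $\K_c=0$ under two hypotheses: the dimension of the kernel is constant near $c$, and clean pairs are dense for every $(y,\eta)$ with $y\in\oB$. Let $h\in\K_c$. It is smooth, so we may use it in \eqref{eqn a}. Let $\mathcal X$ be as in Thm.~\ref{thm fredholm}, with $c_0=c$.

\smallskip
\emph{Step 1: the second variation lies in the range of $F_c$.} For $k\in L^2(B;\E)$, put
$$
Gk\,(f,g)=\Big\langle k,\int_I\big[\str(\dot u)\odot\str(v)+\str(u)\odot\str(\dot v)\big]dt\Big\rangle .
$$
Energy estimates give $\|Gk\|\le C\|k\|_0$. We claim that there is a $k'\in\mathcal X$ with
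\begin{equation}\label{eqn range}
F_ck'+Gk=0 .
\end{equation}

First let $k\in C_0^\infty(B;\E)$ and $c_\epsilon=c+\epsilon k$. The projection $\K_{c_\epsilon}\to\K_c$ along $\mathcal X$ is injective, hence onto by the equality of dimensions. So there is $k_\epsilon\in\mathcal X$ with $h+\epsilon k_\epsilon\in\K_{c_\epsilon}$, that is,
$$
F_{c_\epsilon}k_\epsilon=-\epsilon^{-1}(F_{c_\epsilon}h-F_ch).
$$
The right side is bounded in norm by the energy estimates. For fixed sources it tends to $-Gk$, by \eqref{eqn first var} and the symmetry of mixed partial derivatives. By \eqref{eqn stable}, the $k_\epsilon$ are bounded in $H^{-\ell}$, and any weak limit $k'$ satisfies \eqref{eqn range}. Another use of \eqref{eqn stable} gives $\|k'\|_{-\ell}\le C\|k\|_0$. The claim then extends to all $k\in L^2(B;\E)$ by density.

\smallskip
\emph{Step 2: $\alpha$ does not depend on the pair.} Fix $y\in B$ and $\eta\neq0$. By \eqref{eqn prod}, \eqref{eqn prod dot} and \eqref{eqn range}, the operators \eqref{eqn W} of any clean pair for $(y,\eta)$ satisfy
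$$
Wk'+W'k\in C^\infty .
$$
Choose 21 clean pairs for which $\mathbf W$ is elliptic at $(y,-\eta)$, and let $\mathbf E$ be a microlocal inverse of $\mathbf W$. Then $k'\equiv-\mathbf E\mathbf W'k$ microlocally there. For any further clean pair, $(W'-W\mathbf E\mathbf W')k$ is consequently smooth at $(y,-\eta)$, for every $k\in L^2(B;\E)$. The principal symbol of this operator must vanish at that point. By \eqref{eqn symbols}, this means that
$$
\alpha\,\sigma(W)=\sigma(W)\,\sigma(\mathbf W)^{-1}\operatorname{diag}(\alpha_1,\dots,\alpha_{21})\,\sigma(\mathbf W),
$$
where the $\alpha_j$ belong to the 21 chosen pairs and $\alpha$ to the further one. As $\sigma(W)\ne0$, $\alpha$ is one of the $\alpha_j$.

The function \eqref{eqn alpha} is continuous on the disc of reflection pairs, and it takes finitely many values on a dense subset. It is therefore a constant, $\varphi(\eta)$. The function $\varphi$ is positively homogeneous of degree one. Evaluating $\alpha$ on the backscattering pair $\xi=-\xi^*=\eta/\mu(y,\eta)$ shows that it is continuous. We have proved that
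\begin{equation}\label{eqn functional}
a^-(y,\xi)+a^+(y,\xi^*)=\varphi(\xi-\xi^*)\qquad\text{for all }\xi\ne\xi^*\text{ in }\Sigma_y .
\end{equation}

\smallskip
\emph{Step 3: $a^-$ is linear in $\xi$.} Letting $\xi^*\to\xi$ in \eqref{eqn functional} gives $a^+=-a^-$. Reversing the rays gives $a^+(y,\xi)=a^-(y,-\xi)$, so $a^-$ is odd. Now divide \eqref{eqn functional} by $|\xi-\xi^*|$ and again let $\xi^*\to\xi$. We find that $\varphi=d_\xi a^-$ on $T_\xi\Sigma_y$. Every plane through the origin occurs as such a tangent space. So $\varphi$ is linear on every plane, and hence linear. Then $a^--\varphi$ is constant and odd on $\Sigma_y$. Thus
$$
a^-(y,\xi)=V(y)\cdot\xi
$$
for a vector field $V$ that is smooth on $\oB$. On $\partial B$, $a^-$ vanishes on the covectors of entering rays, so $V|_{\partial B}=0$.

\smallskip
\emph{Step 4: $h=0$.} By \eqref{eqn a}, $H_\mu(V\cdot\xi)=\dot\mu$. Multiplied by $2\mu$, this reads
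$$
\partial_\xi\lambda\cdot(DV)^T\xi=p\cdot\Gamma_{h+V\cdot\nabla c}\,p .
$$
By Prop.~\ref{prop conformal}, the symmetric part of $DV$ is scalar at every point, so $V$ is a conformal Killing field. By Liouville's theorem it is a polynomial of degree at most two. It vanishes on $\partial B$, so $V=(|x|^2-r^2)e$ for a constant vector $e$, where $r$ is the radius of $B$. This field is conformal only if $e=0$. Hence $V=0$, and the last assertion of Prop.~\ref{prop conformal} gives $h=0$.
\end{proof}

\section{The nonlinear problem}\label{sec nonlinear}

The passage from a linear estimate with loss of derivatives to H\"older stability follows the scheme of Stefanov and Uhlmann \cite{SU09}.

\begin{proof}[Proof of Thm.~\ref{thm main}]
Take $\mathcal U$ from Thm.~\ref{thm generic}. It contains $c_\infty$ under the stated condition, by Cor.~\ref{cor constant}. For $c_0\in\mathcal U$, \eqref{eqn stable} holds on all of $H_B^{-\ell}$, uniformly in a neighborhood $\mathcal V$ of $c_0$. Let $c_1\in\mathcal V$, let $h$ be $c_2-c_1$ in $\Omega$ and zero elsewhere, and put $\delta=\|\N_{c_1}-\N_{c_2}\|$.

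Let $u=u^f$ and $v=v^g$ be waves for $c_1$ whose sources have $H^6$ norms at most one. They are bounded in $C^2$. Let $u_2$ solve \eqref{eqn wave} for $c_2$ in $\Omega$, with the same initial and boundary values as $u$. Green's formula gives
$$
\langle(\N_{c_2}-\N_{c_1})u|_{\partial\Omega},v|_{\partial\Omega}\rangle=\int_I\int_\Omega h(\str(u_2),\str(v))\,dx\,dt .
$$
The difference $u_2-u$ has zero initial and boundary values and solves the equation for $c_2$ with source $-L_hu$. By the energy estimate and Korn's inequality, $\|u_2-u\|_{H^1(I\times\Omega)}\le C\|h\|_{C^1(\overline\Omega)}$. Set $z=\|h\|_{H^\ell(\Omega)}$, which controls the $C^1$ norm. Then
$$
\|h\|_{-\ell}\le C\|F_{c_1}h\|\le C(\delta+z^2).
$$
Pairing $h$ with an $H^\ell$ extension of $h|_\Omega$, we obtain $\|h\|_{L^2(\Omega)}^2\le Cz(\delta+z^2)$.

Since $\|h\|_{H^m(\Omega)}$ is bounded, interpolation gives $z\le C\|h\|_{L^2(\Omega)}^{1-\ell/m}$. Hence
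$$
z^{(m+\ell)/(m-\ell)}\le C(\delta+z^2).
$$
Choose $m>3\ell$ so large that $(m-\ell)/(m+\ell)\ge\nu$. The exponent on the left is then less than two. If $\epsilon$ is small, then $z\le1$ and the last term can be absorbed. Thus $z\le C\delta^\nu$.
\end{proof}

\section{Appendix: Generic tensors and generic rays}\label{sec appendix}

\begin{prop}\label{prop G}
$\G$ is open and dense in the open set of stiffness tensors satisfying Def.~\ref{def G}(i).
\end{prop}

\begin{proof}
We check conditions (ii), (iv) and (iii) in turn. An isotropic tensor has $\beta=k_1|\xi|^2|p|^2+k_2(\xi\cdot p)^2$ with $k_1,k_2>0$.

(ii) This is a Zariski open condition, so it suffices to find one complex $c$ satisfying it. For complex $\xi\ne0$, the map $p\mapsto\xi\odot p$ is injective, so $c\mapsto\Gamma_c(\xi)$ is onto the symmetric matrices. By Sard's theorem, for almost every $c$ the map $(\xi,\omega)\mapsto\omega^2-\Gamma_c(\xi)$ is transverse, on $\xi\neq0$, to the strata of matrices of given rank. The surface is then smooth at points of corank one. The points of higher corank have codimension three, so they form a finite subset of $\C\mathbb P^3$.

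(iv) The pairs with $M-K$ scalar always give a symmetric form. So (iv) says that a linear map depending polynomially on $c$ has the largest possible rank, and one example suffices. For an isotropic tensor, the form in (iv) is symmetric exactly when
$$
k_1\big[(\xi\cdot M\xi)|p|^2-(p\cdot Mp)|\xi|^2\big]+k_2(\xi\cdot p)\,p\cdot(M-M^T-2K)\xi=0 .
$$
Taking $\xi\perp p$ shows that $M+M^T$ is scalar. Then $M-M^T=2K$, as required.

(iii) An involution preserving $P_c$ preserves the positive quadratic form $\tr\Gamma_c$ and the quartic form $\tr\Gamma_c^2$. The first fact confines it to a compact set, so (iii) is open. The pairs consisting of a positive quadratic form and a quartic form with a common mirror depend on $6+2+9=17$ parameters, out of $6+15=21$. It is therefore enough to show that the polynomial map $c\mapsto(\tr\Gamma_c,\tr\Gamma_c^2)$ has an invertible differential at one point.

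At an isotropic tensor, an element $h$ of the kernel of the differential satisfies $\tr\Gamma_h=0$ and $\beta_h(\xi,\xi)=0$. The symmetric biquadratic forms vanishing on the diagonal form a six-dimensional space, so $\beta_h=q(\xi\times p)$ for a quadratic form $q$. Then $0=\tr\Gamma_h(\xi)=|\xi|^2\tr q-q(\xi)$, which forces $q=0$.
\end{proof}

The following transversality argument is in the spirit of Stolk's work on generic acoustic backgrounds in the plane \cite{St00}.

\begin{prop}\label{prop TIC}
For $c$ in a residual subset of $\M_T$, the clean pairs are dense among the reflection pairs for every $(y,\eta)$ with $y\in\oB$.
\end{prop}

\begin{proof}
\emph{Moving an endpoint.} Replacing $c$ by $e^{2w}c$, with $w\in C_0^\infty(B)$, preserves $\G$ and replaces $\mu$ by $e^w\mu$. Consider a ray segment $\gamma|_{[0,t]}$ with endpoints in $\oB$; its interior lies in $B$. Take a short subarc that misses the endpoints and the rest of the segment. We claim that, to first order, functions $w$ supported near this subarc move $\gamma(t)$ in every direction.

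Let $e$ be a covector at $\gamma(t)$, and let $Y=(Y_x,Y_\xi)$ solve the linearized Hamilton equations with $Y(t)=(0,e)$. Up to sign, the pairing of $e$ with the variation of $\gamma(t)$ is
$$
\int_0^t\big[dw(Y_x)+w\,d\mu(Y)\big]ds .
$$
Suppose that this always vanishes. Taking $w=0$ on $\gamma$, we see that $Y_x$ is parallel to $\dot\gamma$ on the subarc. By homogeneity, $\xi\cdot Y_x$ is constant along the ray, hence zero, while $\xi\cdot\dot\gamma=1$. So $Y_x=0$ on the subarc, and then $d\mu(Y)=0$ there. The linearized equations give $\partial_\xi^2\mu\,Y_\xi=0$, so that $Y_\xi$ is parallel to $\xi$. Together with $d\mu(Y)=0$ this gives $Y=0$. Hence $e=0$, which proves the claim.

Two rays that are tangent at some point trace the same curve, and no ray is closed. Thus finitely many segments of distinct rays have finitely many intersections and self-intersections. By the claim, their endpoints can be moved independently.

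\smallskip
\emph{Transversality.} Let $\Psi(c,z)$ be a smooth map into $\R^9$, where $z$ ranges in a manifold of dimension less than nine. Then the $c$ for which $\Psi(c,\cdot)$ has a zero with $\partial_c\Psi$ surjective form a meagre set. Indeed, the set where $\partial_c\Psi$ is surjective is covered by countably many products, with compact second factors, on each of which a fixed finite dimensional family of perturbations suffices. On each product, the $c$ admitting a zero form a relatively closed set, which has no interior by Sard's theorem.

For $v_1,v_2,v_3\in\mathbb Q^3\setminus0$, let $\gamma_j$ be the ray starting at $y$ with covector $\xi_j=v_j/\mu(y,v_j)$. Given a unit covector $\eta$, let $\gamma_j^*$ be the other ray of the reflection pair containing $\xi_j$, where this is defined. We apply the preceding remark to the countably many maps
$$
\Psi_1=\big(\gamma_j(t_j)-y\big)_{j=1}^3,\qquad\Psi_2=\big(\gamma_j(t_j)-\gamma_j^*(t_j)\big)_{j=1}^3,\qquad t_j\ne0 .
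$$
Besides $c$, they depend on $6$ and $8$ variables. Let $c$ lie outside all the resulting meagre sets, and let $y\in\oB$.

The covectors in $\Sigma_y$ whose rays return to $y$ form a closed set. If it had interior, it would contain three rational directions with distinct rays, because each ray passes through $y$ only finitely often. This would give a zero of $\Psi_1$ with $\partial_c\Psi_1$ surjective. So the set is nowhere dense.

Now suppose that some open set of pairs for $(y,\eta)$ contains no clean pair. In it we can choose three pairs, with rational incident directions, such that none of the six rays returns to $y$ and no two of the six covectors are equal or opposite. The six rays are then distinct. Their collisions in $\oB$ give a zero of $\Psi_2$ with $\partial_c\Psi_2$ surjective, which is a contradiction.
\end{proof}

\end{document}
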